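\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\wind}{wind}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Graphs with bounded stack-number are hard to lay out}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $s_0$ such that, for every $\epsilon>0$, it is NP-hard to distinguish $n$-vertex graphs with stack-number (book thickness) at most $s_0$ from those with stack-number at least $n^{1/3-\epsilon}$. This holds for graphs of bounded maximum degree. Thus, unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm approximates the stack-number within any function of the optimum times $n^{1/3-\epsilon}$. The best published hardness factor known to us is $3/2$.

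The same reduction shows that the geometric overlap number of a bounded-degree $3$-uniform hypergraph is NP-hard to approximate within $n^{1-\epsilon}$. This exponent is optimal. The gap comes from Gromov's topological overlap theorem, and the PCP theorem is not used.
\end{abstract}

\maketitle

\section{Introduction}

Stack layouts, also called book embeddings, model problems in circuit layout, in the design of processor arrays~\cite{CLR87} and in the study of RNA~\cite{HS99}. In such applications a good layout has to be computed from the graph. This paper concerns how well that can be done.

Let $[n]=\{1,\dots,n\}$. Graphs are finite and simple. Given a linear order $\prec$ on the vertices of a graph $G$, edges $uv$ and $xy$ \emph{cross} if $u\prec x\prec v\prec y$. A \emph{stack} is a set of edges no two of which cross. An \emph{$s$-stack layout} of $G$ is a linear order on $V(G)$ and a partition of $E(G)$ into at most $s$ stacks. The least such $s$ is the \emph{stack-number} $\sn(G)$.

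Deciding whether $\sn(G)\le 2$ is NP-complete~\cite{Wig82,CLR87}, so approximating the stack-number within a factor less than $3/2$ is NP-hard. We know of no stronger published hardness factor. Later algorithmic work has treated exact and parameterized computation~\cite{BGMN20,GMOPR24}. Graphs with $\sn(G)\le2$ are planar, so a $4$-stack layout of such a graph can be found in linear time~\cite{Yan89}. For general graphs, a randomized polynomial-time algorithm of Malitz~\cite{Mal94} uses $O(\sqrt{|E(G)|})$ stacks. An $n$-vertex graph has at most $(\sn(G)+1)n$ edges~\cite{BK79}, so this is $O(\sqrt{\sn(G)\,n})$ stacks.

These results leave open whether a graph that is promised to have bounded stack-number can be efficiently laid out with polylogarithmically many stacks, or even with $n^{o(1)}$ stacks. Our main result answers this question in the negative, assuming $\mathrm{P}\neq\mathrm{NP}$. Throughout, $s_0=3\cdot10^5$. We have not tried to optimize this constant.

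\begin{thm}\label{t:main}
For every $\epsilon>0$, it is NP-hard to distinguish between
\[
\sn(G)\le s_0\qquad\text{and}\qquad \sn(G)\ge n^{1/3-\epsilon}
\]
for $n$-vertex graphs $G$ with maximum degree at most $54$.
\end{thm}

Since $s_0$ is a constant, Theorem~\ref{t:main} (applied with $\epsilon/2$) also excludes guarantees that depend arbitrarily on the optimum.

\begin{cor}\label{c:approx}
Let $\varphi$ be any function and let $\epsilon>0$. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm finds a layout with at most $\varphi(\sn(G))\,n^{1/3-\epsilon}$ stacks for every $n$-vertex graph $G$ with maximum degree at most $54$.
\end{cor}

Malitz's algorithm achieves a guarantee of this form with exponent $1/2$. We do not determine where between $1/3$ and $1/2$ the threshold lies.

Theorem~\ref{t:main} follows from a stronger geometric statement. A \emph{drawing} of $G$ is a map from $V(G)$ to $\R^2$, with edges represented by segments. It is \emph{generic} if it is injective and no three vertices are collinear. A triangle of $G$ \emph{covers} the points in the convex hull of its three vertices. Let $\ov(G)$ be the least $t$ such that $G$ has a drawing in which every point is covered by at most $t$ triangles. Finitely many compact sets with empty intersection still have empty intersection after a small perturbation, so the minimum is attained by a generic drawing.

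\begin{thm}\label{t:reduction}
There is a constant $\beta>0$ with the following property. Given an $m$-vertex planar graph $F$ with maximum degree at most $4$ and an integer $h\ge2$, one can construct, in time polynomial in $m$ and $2^h$, a graph $G$ with maximum degree at most $54$ and $2^h\le |V(G)|\le 601\,mh^22^h$ such that:
\begin{itemize}
\item[(a)] if $F$ is $3$-colourable, then $\sn(G)\le s_0$;
\item[(b)] if $F$ is not $3$-colourable, then $\ov(G)\ge\beta\,2^h/h^2$.
\end{itemize}
\end{thm}

The link between overlap and stack-number is due to Eppstein, Hickingbotham, Merker, Norin, Seweryn and Wood~\cite{EHMNSW}. They used it to show that an $n$-vertex cubical grid in three dimensions, with diagonals, has stack-number $\Theta(n^{1/9})$. We need the following lemma of theirs.

\begin{lem}[{\cite[Section 4]{EHMNSW}}]\label{l:triangles}
Consider a family of pairwise intersecting triangles in the plane whose vertices are all distinct and lie on one circle. If their sides can be partitioned into $s$ non-crossing sets, then the family has at most $s^3$ members.
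\end{lem}

Suppose that $G$ has maximum degree at most $54$, and draw $G$ on a circle in the order of an optimal stack layout. Each vertex lies in at most $\binom{54}{2}=1431$ triangles. So among any $t$ triangles that cover one point we can greedily choose at least $t/4293$ that are vertex-disjoint. By Lemma~\ref{l:triangles},
\begin{equation}\label{e:ovsn}
\ov(G)\le 4293\,\sn(G)^3.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main} from Theorem~\ref{t:reduction}]
It is NP-complete to decide whether a planar graph $F$ with maximum degree at most $4$ is $3$-colourable~\cite{GJS76}. By adding isolated vertices we may assume that $m=|V(F)|$ is large in terms of $\epsilon$. Apply Theorem~\ref{t:reduction} with $h=\lceil(2/\epsilon)\log_2m\rceil$. This takes time polynomial in $m$, and $n=|V(G)|$ satisfies $m\le n^{\epsilon/2}$ and $h\le\log_2n$. If $F$ is $3$-colourable, then $\sn(G)\le s_0$. Otherwise,
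\begin{equation}\label{e:gap}
\ov(G)\ge\frac{\beta\,2^h}{h^2}\ge\frac{\beta\,n}{601\,m(\log_2n)^4}.
\end{equation}
For large $m$ this is at least $n^{1-\epsilon}$, and \eqref{e:ovsn} gives $\sn(G)\ge n^{1/3-\epsilon}$.
\end{proof}

The graph in Theorem~\ref{t:reduction} has two ingredients. In a drawing, a cycle \emph{catches} a point $p$ if it passes through $p$ or has non-zero winding number about $p$. The first ingredient is a bipartite graph $B_h$, defined in Section~\ref{s:frame}. It has $h^22^h$ vertices and maximum degree at most $6$, and each vertex lies in at most $15$ cycles of length $4$. We call these cycles \emph{squares}.

\begin{lem}\label{l:frame}
There is a constant $\beta>0$ such that, for every $h\ge2$ and every generic drawing of $B_h$, some point is caught by at least $\beta\,2^h/h^2$ squares.
\end{lem}

The second ingredient is a graph $H_F$, defined in Section~\ref{s:gadget} and computable from $F$ in polynomial time. It has a distinguished induced $4$-cycle $\gamma$, whose vertices have degree $4$. It has at most $160m$ other vertices, each of degree at most $54$.

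\begin{lem}\label{l:gadget}
If $F$ is not $3$-colourable, then in every drawing of $H_F$, every point caught by $\gamma$ is covered by a triangle of $H_F$.
\end{lem}

Let $G_{F,h}$ be obtained from $B_h$ by taking a new copy of $H_F$ for each square, and identifying its cycle $\gamma$ with that square. In Section~\ref{s:upper} we prove the following.

\begin{lem}\label{l:layout}
If $F$ is $3$-colourable, then $\sn(G_{F,h})\le s_0$.
\end{lem}

These three lemmas imply Theorem~\ref{t:reduction} with $G=G_{F,h}$. Vertices of $B_h$ have degree at most $6+15\cdot2=36$ in $G$. There are at most $\frac{15}{4}h^22^h$ squares, so $|V(G)|\le(1+600m)h^22^h$. Part (a) is Lemma~\ref{l:layout}. For (b), take a generic drawing of $G$ and the point $p$ given by Lemma~\ref{l:frame}. For each square that catches $p$, Lemma~\ref{l:gadget} gives a triangle covering $p$ in the corresponding copy of $H_F$. These triangles are distinct, since each has a vertex outside $B_h$.

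\section{Connections}

Several related layout parameters have polylogarithmic approximation algorithms, including cutwidth~\cite{LR99} and bandwidth~\cite{Fei00}. For graphs of bounded degree, one can also efficiently find drawings whose number of crossings~\cite{Chu11}, and embeddings whose Euler genus~\cite{CS13}, is polynomial in the optimum and $\log n$. Corollary~\ref{c:approx} shows that stack-number has no algorithm of either kind.

The \emph{overlap number} of a $3$-uniform hypergraph, studied by Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP12}, is the largest $c$ such that every map from the vertices to $\R^2$ has a point covered by at least a $c$-fraction of the hyperedges. For the hypergraph of triangles of $G$, it equals $\ov(G)$ divided by the number of triangles. In the proof of Theorem~\ref{t:main} we have $\ov(G)\le4293s_0^3$ when $F$ is $3$-colourable, and $\ov(G)\ge n^{1-\epsilon}$ otherwise. This gives the following.

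\begin{cor}
For every $\epsilon>0$, it is NP-hard to approximate the overlap number of an $n$-vertex $3$-uniform hypergraph of bounded degree within a factor $n^{1-\epsilon}$.
\end{cor}

The exponent is optimal. Such a hypergraph has $O(n)$ hyperedges, so its overlap number lies between $\Omega(1/n)$ and $1$.

The \emph{twist-number} of $G$ is the least $t$ such that some vertex order has no $t+1$ pairwise crossing edges. It is at most $\sn(G)$. Conversely, Davies~\cite{Dav22} proved that circle graphs with clique number $t\ge2$ have chromatic number $O(t\log t)$, so $\sn(G)\in O(t\log t)$. Hence the difficulty in Theorem~\ref{t:main} is already present in the choice of the order.

\begin{cor}
For every $\epsilon>0$, it is NP-hard to distinguish twist-number at most $s_0$ from twist-number at least $n^{1/3-\epsilon}$ for $n$-vertex graphs with maximum degree at most $54$.
\end{cor}

The Exponential Time Hypothesis~\cite{IP01} implies that $3$-SAT on $N$ variables cannot be solved in time $2^{o(N)}$. Under this hypothesis the loss of $n^\epsilon$ becomes polylogarithmic.

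\begin{cor}
Assume the Exponential Time Hypothesis. Then there is a constant $b$ such that no polynomial-time algorithm distinguishes $\sn(G)\le s_0$ from $\sn(G)\ge n^{1/3}/(\log n)^b$ for $n$-vertex graphs $G$ with maximum degree at most $54$.
\end{cor}

\begin{proof}
Reduce a $3$-SAT instance on $N$ variables to the $3$-colourability of a planar graph $F$ with maximum degree at most $4$ and $m\le N^a$ vertices, where $a$ is a constant. Apply Theorem~\ref{t:reduction} with $h=\lceil\sqrt N\rceil$. Then $n\le2^{O(\sqrt N)}$ and $m\le(\log_2n)^{2a}$. For an unsatisfiable instance, \eqref{e:ovsn} and \eqref{e:gap} give $\sn(G)^3\in\Omega(n/(\log n)^{2a+4})$. With $b=a+2$, an algorithm as in the statement would therefore solve $3$-SAT in time $2^{O(\sqrt N)}$.
\end{proof}

\section{Proof of Lemma~\ref{l:frame}}\label{s:frame}

The graph $B_h$ is a two-dimensional relative of the cube-connected cycles~\cite{PV81}. Its vertex set is $[h]\times[h]\times\{0,1\}^h\subseteq\Z^{h+2}$. Vertices $(i,j,x)$ and $(i',j',x')$ are adjacent if
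\begin{itemize}
\item $x=x'$ and $|i-i'|+|j-j'|=1$, or
\item $(i,j)=(i',j')$, and $x$ and $x'$ differ in exactly one coordinate, which is coordinate $i$ or coordinate $j$.
\end{itemize}
So $B_h$ is a subgraph of the integer lattice with maximum degree at most $6$. In particular, it is bipartite, and each of its $4$-cycles bounds a unit square of the lattice. Two edges at a vertex lie in at most one common square, so each vertex lies in at most $\binom62=15$ squares. Since $h\ge2$, every edge lies in a square.

We use the planar case of Gromov's topological overlap theorem.

\begin{thm}[{\cite[p.~419]{Gro10}}]\label{t:gromov}
There is a constant $\alpha>0$ with the following property. For $M\ge3$, let $\Sigma_M$ be the $2$-skeleton of the simplex with $M$ vertices. For every continuous map $\Sigma_M\to\R^2$, some point lies in the images of at least $\alpha M^3$ triangles of $\Sigma_M$.
\end{thm}

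We transfer this theorem to $B_h$ by the method of~\cite[Section 3]{EHMNSW}. Simply connected subcomplexes are used to map $\Sigma_M$ into a complex, so that no cell is used by too many triangles.

Let $X\subseteq\R^{h+2}$ be the union of the closed unit squares bounded by the $4$-cycles of $B_h$. It is a $2$-dimensional complex with $1$-skeleton $B_h$. Let $Q$ be the $2$-skeleton of the cube $[0,1]^h$. For a closed face $\sigma$ of $Q$, let $X_\sigma$ be the subcomplex $X\cap(\R^2\times\sigma)$.

\begin{lem}\label{l:lift}
There is a continuous map $g\colon Q\to X$ such that $g(\sigma)\subseteq X_\sigma$ for every face $\sigma$ of $Q$.
\end{lem}

\begin{proof}
It suffices to show that every $X_\sigma$ is non-empty, connected and simply connected. Then $g$ can be defined on the vertices, edges and $2$-faces of $Q$ in turn. Let $D=[1,h]^2$. If $\sigma$ is a vertex, then $X_\sigma=D\times\sigma$ is a disc.

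Suppose that $\sigma$ is an edge $xx'$ in direction $a$. Let $C=(\{a\}\times[1,h])\cup([1,h]\times\{a\})$. Then
\[
X_\sigma=(D\times\{x\})\cup(C\times\sigma)\cup(D\times\{x'\}).
\]
The union of the first two sets deformation retracts to a disc, and it meets the third in the connected set $C\times\{x'\}$. By van Kampen's theorem, $X_\sigma$ is simply connected.

Finally, suppose that $\sigma$ is a $2$-face with directions $a$ and $b$. Then $X_\sigma$ is connected and contains the disc $Y=\{(a,b)\}\times\sigma$. Every edge of $X_\sigma$ lies in $X_\tau$ for some side $\tau$ of $\sigma$. Join each vertex $(i,j,x)$ of $X_\sigma$ to the corner $(a,b,x)$ of $Y$ by a path in $D\times\{x\}$. Inserting these paths and their reverses shows that every closed walk in $X_\sigma$ is homotopic to a concatenation of paths between corners of $Y$, each inside one $X_\tau$. Since $X_\tau$ is simply connected, each such path is homotopic, with its ends fixed, to a path in $\{(a,b)\}\times\tau$. So the closed walk is homotopic to a loop in $Y$, and is null-homotopic.
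\end{proof}

The next lemma maps a large simplex into the cube by changing coordinates one at a time.

\begin{lem}\label{l:route}
Let $M=2^h$. There is a continuous map $r\colon\Sigma_M\to Q$, and a set $S_T\subseteq\{0,1\}^h$ for each triangle $T$ of $\Sigma_M$, such that:
\begin{itemize}
\item[(i)] each point of $r(T)$ lies in a face of $Q$ with all its vertices in $S_T$;
\item[(ii)] each $w\in\{0,1\}^h$ lies in $S_T$ for at most $\frac32h^2M^2$ triangles $T$.
\end{itemize}
\end{lem}

\begin{proof}
Identify the vertices of $\Sigma_M$ with $\{0,1\}^h$, ordered arbitrarily. For $a\in[h]$ and $t\in[0,h]$, let $\kappa_a(t)=\min\{1,\max\{0,t-a+1\}\}$. For vertices $x<y$, identify the edge $xy$ affinely with $[0,h]$, and map $t$ to the point $P_{xy}(t)$ whose $a$-th coordinate is $x_a+(y_a-x_a)\kappa_a(t)$.

Consider a triangle $T$ with vertices $x<y<z$. Identify it affinely with $\{(t,u):0\le u\le t\le h\}$, with $x,y,z$ at $(0,0),(h,0),(h,h)$. Define
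\[
r(t,u)=P_{xy}(t)+P_{yz}(u)-y.
\]
On the sides $u=0$, $t=h$ and $t=u$, this agrees with $P_{xy}$, $P_{yz}$ and $P_{xz}$ respectively. The $a$-th coordinate of $r(t,u)$ is the convex combination
\[
(1-\kappa_a(t))\,x_a+(\kappa_a(t)-\kappa_a(u))\,y_a+\kappa_a(u)\,z_a.
\]
It is an integer unless $t$ or $u$ lies in $(a-1,a)$. So these definitions give a continuous map $r\colon\Sigma_M\to Q$. Let $S_T$ consist of the points
\[
r(i,j)=(z_1,\dots,z_j,\;y_{j+1},\dots,y_i,\;x_{i+1},\dots,x_h)
\]
for integers $0\le j\le i\le h$.

To prove (i), let $\sigma$ be the smallest face containing $r(t,u)$. Suppose that $t$ and $u$ lie in one interval $(a-1,a)$. Then only coordinate $a$ can be non-integral, and the vertices of $\sigma$ are among $r(a-1,a-1)$, $r(a,a-1)$ and $r(a,a)$. Otherwise $\lceil u\rceil\le\lfloor t\rfloor$, and each vertex of $\sigma$ is obtained by rounding $t$ and $u$ independently up or down. In both cases the vertices of $\sigma$ lie in $S_T$.

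To prove (ii), fix $w$, $i$ and $j$. The equation $r(i,j)=w$ prescribes $h$ of the $3h$ bits of $(x,y,z)$, so it holds for at most $M^2$ triangles. There are $\binom{h+2}{2}\le\frac32h^2$ pairs $(i,j)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:frame}]
Fix a generic drawing of $B_h$. If a square is drawn as a simple polygon, then the points it catches form a closed disc. Otherwise two of its opposite sides cross, and the points it catches form two triangles that meet at the crossing. In both cases this set is contractible. So the drawing extends to a continuous map $f\colon X\to\R^2$ that sends each closed unit square into the set of points caught by its boundary.

Apply Theorem~\ref{t:gromov} to $f\circ g\circ r$. We obtain a point $p$ in the images of at least $\alpha M^3$ triangles. Let $K$ be the number of squares that catch $p$. Let $W$ be the set of all $w\in\{0,1\}^h$ such that one of these squares has a corner of the form $(i,j,w)$. Then $|W|\le4K$.

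Let $T$ be a triangle whose image contains $p$. By Lemmas~\ref{l:lift} and~\ref{l:route}(i), there is a face $\sigma$ with all its vertices in $S_T$, and a point $q\in X_\sigma$ with $f(q)=p$. Choose a closed unit square of $X$ that contains $q$. Its boundary catches $p$. This unit square contains the smallest closed cell of $X$ containing $q$, and that cell lies in $X_\sigma$. So the square has a corner $(i,j,w)$ with $w$ a vertex of $\sigma$. Thus $S_T\cap W\ne\emptyset$. By Lemma~\ref{l:route}(ii),
\[
\alpha M^3\le4K\cdot\tfrac32h^2M^2.
\]
The lemma follows with $\beta=\alpha/6$.
\end{proof}

\section{Proof of Lemma~\ref{l:gadget}}\label{s:gadget}

We encode a colouring of $F$ by winding numbers. Triangles impose linear equations on these numbers, and short cycles bound their size. Brady, Guth and Manin~\cite{BGM20} similarly used integral cohomology classes of bounded norm to encode hard problems in metric geometry. The construction is also related to the NP-complete problem of retracting a graph onto a reflexive $4$-cycle~\cite{FH98}.

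Let $\Z_4$ be the integers modulo $4$. A \emph{ring} is a $4$-cycle with a parametrization $\lambda(0),\dots,\lambda(3)$ by $\Z_4$. To \emph{tie} two disjoint rings $\lambda$ and $\mu$ is to add the edges $\lambda(t)\mu(t)$ and $\lambda(t)\mu(t+1)$ for all $t\in\Z_4$. This creates the triangles
\begin{equation}\label{e:tie}
\lambda(t)\,\mu(t)\,\mu(t+1)\qquad\text{and}\qquad\lambda(t)\,\lambda(t+1)\,\mu(t+1).
\end{equation}

For $k\in\{2,3\}$, the \emph{torus} $R_k$ has vertex set $\Z_4^k$. Distinct vertices $x$ and $y$ are adjacent if every coordinate of $x-y$ lies in $\{-1,0,1\}$. Each non-zero $a\in\{-1,0,1\}^k$ gives a ring $\lambda_a(t)=ta$ in $R_k$. The \emph{$i$-th axis} is $\lambda_{e_i}$, where $e_i$ is the $i$-th unit vector. The \emph{diagonal} is $\lambda_{(1,\dots,1)}$.

Compute a $4$-stack layout of $F$ by the algorithm of Yannakakis~\cite{Yan89}, and let $v_1,\dots,v_m$ be its vertex order. To build $H_F$, take the disjoint union of a ring $\gamma$, a copy $R(v)$ of $R_3$ for each $v\in V(F)$, and a copy $R(uv,c)$ of $R_2$ for each $uv\in E(F)$ and $c\in[3]$. Then:
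\begin{itemize}
\item tie $\gamma$ to the diagonal of $R(v_1)$;
\item for each $k\in[m-1]$, tie the diagonal of $R(v_k)$ to the diagonal of $R(v_{k+1})$;
\item for each $uv\in E(F)$ and $c\in[3]$, tie one axis of $R(uv,c)$ to the $c$-th axis of $R(u)$, and tie its other axis to the $c$-th axis of $R(v)$.
\end{itemize}
There are $64m+48|E(F)|\le160m$ vertices outside $\gamma$. Each $R(v)$ takes part in at most $14$ ties, so the maximum degree is at most $26+2\cdot14=54$. Every edge of $H_F$ lies in a triangle.

\begin{proof}[Proof of Lemma~\ref{l:gadget}]
Suppose that, in some drawing of $H_F$, a point $p$ is caught by $\gamma$ and is covered by no triangle. We construct a proper $3$-colouring of $F$.

No edge passes through $p$. For adjacent vertices $x$ and $y$, let $\theta(x,y)\in(-\pi,\pi)$ be the signed angle from $x$ to $y$ as seen from $p$. Put $\theta(x,x)=0$. If $x,y,z$ lie in a common clique, then $p$ is outside their convex hull, and so
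\begin{equation}\label{e:flat}
\theta(x,y)+\theta(y,z)=\theta(x,z).
\end{equation}
The winding number of a ring $\lambda$ about $p$ is the integer
\[
\wind(\lambda)=\frac1{2\pi}\sum_{t\in\Z_4}\theta(\lambda(t),\lambda(t+1)).
\]
The sum has absolute value less than $4\pi$, so
\begin{equation}\label{e:short}
|\wind(\lambda)|\le1.
\end{equation}

We first show that tied rings $\lambda$ and $\mu$ have the same winding number. Applying \eqref{e:flat} to the two triangles in \eqref{e:tie} gives
\[
\theta(\lambda(t),\lambda(t+1))+\theta(\lambda(t+1),\mu(t+1))
=\theta(\lambda(t),\mu(t))+\theta(\mu(t),\mu(t+1)).
\]
Summing over $t\in\Z_4$ gives $\wind(\lambda)=\wind(\mu)$.

We next show that in each torus, for every non-zero $a\in\{-1,0,1\}^k$,
\begin{equation}\label{e:linear}
\wind(\lambda_a)=\sum_{i=1}^k a_i\wind(\lambda_{e_i}).
\end{equation}
By reducing modulo $4$, define $\theta(x,y)$ for all $x,y\in\Z^k$ that lie in a common unit cube. The corners of a unit cube reduce to a clique, so \eqref{e:flat} holds for them. In particular, $\theta$ sums to zero around every unit square of $\Z^k$. Hence there is a function $\phi\colon\Z^k\to\R$ with $\theta(x,y)=\phi(y)-\phi(x)$ for every lattice edge $xy$. By \eqref{e:flat}, this equation then holds for any two corners of a unit cube. Since $\theta$ is periodic, $\phi(x+4e_i)-\phi(x)$ is independent of $x$, and it equals $2\pi\wind(\lambda_{e_i})$. Now \eqref{e:linear} follows from $2\pi\wind(\lambda_a)=\phi(4a)-\phi(0)$.

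Choose $a\in\{-1,1\}^k$ so that every term on the right of \eqref{e:linear} is non-negative. By \eqref{e:short}, $\sum_i|\wind(\lambda_{e_i})|\le1$. So \emph{each torus has at most one axis with non-zero winding number}.

Since $\gamma$ catches $p$ and does not pass through it, $\wind(\gamma)\ne0$. By the ties, the diagonal of every $R(v)$ has non-zero winding number. By \eqref{e:linear}, there is $\chi(v)\in[3]$ such that the $\chi(v)$-th axis of $R(v)$ has non-zero winding number. If $\chi(u)=\chi(v)=c$ for some edge $uv$, then both axes of $R(uv,c)$ have non-zero winding number, which is impossible. So $\chi$ is a proper $3$-colouring of $F$.
\end{proof}

\section{Upper Bound}\label{s:upper}

This section proves Lemma~\ref{l:layout}. A proper colouring of $F$ lets us cut each copy of $H_F$ into four parts, and place each part next to one corner of its square. Edges between different parts follow the order $v_1,\dots,v_m$. Edges within a part follow the stack layout of $F$.

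\begin{lem}\label{l:cut}
Suppose that $F$ is $3$-colourable. Then there are maps $\rho\colon V(H_F)\to\Z_4$ and $\eta\colon V(H_F)\to[m]$ such that:
\begin{itemize}
\item[(i)] $\rho(\gamma(t))=t$ and $\eta(\gamma(t))=1$ for all $t\in\Z_4$;
\item[(ii)] every edge $xy$ of $H_F$ satisfies at least one of
\begin{itemize}
\item[(A)] $\rho(x)-\rho(y)\in\{-1,0,1\}$ and $|\eta(x)-\eta(y)|\le1$,
\item[(B)] $\rho(x)=\rho(y)$ and $v_{\eta(x)}v_{\eta(y)}\in E(F)$;
\end{itemize}
\item[(iii)] the pair $(\rho,\eta)$ takes each value at most $209$ times.
\end{itemize}
\end{lem}

\begin{proof}
Let $\chi\colon V(F)\to[3]$ be a proper colouring. Define the maps on $\gamma$ by (i). On $R(v_k)$, let $\rho$ be coordinate $\chi(v_k)$ and let $\eta=k$. Now consider a torus $R(e,c)$. At most one end of $e$ has colour $c$. If the end $v_k$ has colour $c$, then let $\rho$ be the coordinate along the axis tied to $R(v_k)$, and let $\eta=k$. If neither end has colour $c$, then let $\rho=0$ and let $\eta$ be the smaller index of an end of $e$.

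Edges within $\gamma$ or within a torus satisfy (A). Call a ring $\lambda$ \emph{active} if $\rho(\lambda(t))=t$ for all $t$. The ring $\gamma$ and the diagonals of the tori $R(v)$ are active, so the edges of the ties between them satisfy (A).

It remains to consider a tie between the $c$-th axis of $R(u)$ and an axis of $R(uv,c)$. If $\chi(u)=c$, then both rings are active and have the same value of $\eta$, so (A) holds. If $\chi(u)\ne c$, then $\rho$ vanishes on the $c$-th axis of $R(u)$. It also vanishes on the tied axis of $R(uv,c)$, because on that torus $\rho$ is either zero or the other coordinate. The two values of $\eta$ are equal or are the indices of $u$ and $v$. So (A) or (B) holds. This proves (ii).

A value $(t,k)$ is taken by at most one vertex of $\gamma$, by $16$ vertices of $R(v_k)$, and otherwise only in the at most $12$ tori $R(e,c)$ with $e$ incident to $v_k$. The total is at most $1+16+12\cdot16=209$.
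\end{proof}

Let $J$ be the graph with vertex set $V(B_h)\times[m]$ in which distinct vertices $(q,k)$ and $(q',k')$ are adjacent if
\begin{itemize}
\item $q$ and $q'$ are equal or adjacent in $B_h$, and $|k-k'|\le1$, or
\item $q=q'$ and $v_kv_{k'}\in E(F)$.
\end{itemize}
To lay out $J$ we reverse one side of a bipartition. This is the usual way to turn a queue layout of a bipartite graph into a stack layout~\cite{Pem92,DPW04}.

\begin{lem}\label{l:J}
$\sn(J)\le28$.
\end{lem}

\begin{proof}
Order $V(B_h)\subseteq\Z^{h+2}$ lexicographically. Every edge of $B_h$ joins a vertex $(i,j,x)$ to its image under one of the following four partial maps:
\[
(i+1,j,x),\qquad(i,j+1,x),\qquad(i,j,x+e_i),\qquad(i,j,x+e_j).
\]
Here addition is over $\Z$, and each map is defined when its value is a vertex. The first two maps are translations. The last two preserve $(i,j)$ and are translations for each fixed $(i,j)$. So all four are strictly increasing, and so are their inverses.

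Call a vertex of $B_h$ even or odd according to its coordinate sum. Restrict the four maps and their inverses to even vertices. We obtain eight strictly increasing partial maps $\psi$ from even to odd vertices, such that every edge of $B_h$ has the form $q\,\psi(q)$ for one of them.

Order $V(J)$ as follows. First list the pairs $(q,k)$ with $q$ even in increasing lexicographic order. Then list those with $q$ odd in decreasing lexicographic order. Each set $\{q\}\times[m]$ is an interval, ordered as in the stack layout of $F$ or in reverse. Edges between consecutive vertices cross nothing. So the edges within these intervals fit in four stacks in total.

Every other edge joins some $(q,k)$ with $q$ even to $(\psi(q),k+\delta)$, where $\psi$ is one of the eight maps and $\delta\in\{-1,0,1\}$. For fixed $\psi$ and $\delta$, the map $(q,k)\mapsto(\psi(q),k+\delta)$ is strictly increasing in the lexicographic order. The odd side comes last and is reversed, so the corresponding edges are pairwise nested and form a stack. This uses $24$ further stacks.
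\end{proof}

Let $J\boxtimes K_t$ be obtained from $J$ by replacing each vertex by a clique of size $t$ and each edge by a complete bipartite graph. We use the following bound.

\begin{lem}[{\cite[Section 6]{EHMNSW}}]\label{l:blowup}
If $J$ is any graph with at least one edge, then $\sn(J\boxtimes K_t)\le3t\sn(J)$ for every integer $t\ge1$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:layout}]
Consider a square of $B_h$, and let $q_t$ be the corner identified with $\gamma(t)$. Send each vertex $x$ of the attached copy of $H_F$ to $(q_{\rho(x)},\eta(x))\in V(J)$. By Lemma~\ref{l:cut}(i), a vertex $q$ of $B_h$ is sent to $(q,1)$ by every copy that contains it. So this defines a map $V(G_{F,h})\to V(J)$.

Every edge of $G_{F,h}$ lies in a copy of $H_F$. By Lemma~\ref{l:cut}(ii), its ends have equal or adjacent images. Each vertex of $B_h$ lies in at most $15$ squares, so by Lemma~\ref{l:cut}(iii), each vertex of $J$ has at most $15\cdot209=3135$ preimages. Hence $G_{F,h}$ is isomorphic to a subgraph of $J\boxtimes K_{3135}$. By Lemmas~\ref{l:J} and~\ref{l:blowup},
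\[
\sn(G_{F,h})\le3\cdot3135\cdot28=263340\le s_0.\qedhere
\]
\end{proof}

This completes the proofs of Theorems~\ref{t:reduction} and~\ref{t:main}.

\section{Open Problems}

\begin{itemize}
\item Can the exponent $1/3$ in Theorem~\ref{t:main} be raised to $1/2$, matching Malitz's algorithm? Inequality~\eqref{e:ovsn} cannot give this, since $\ov(G)\in O(n)$ for graphs of bounded degree.
\item What is the least $s$ for which it is NP-hard to distinguish $\sn(G)\le s$ from $\sn(G)\ge n^{\Omega(1)}$? It is at most $s_0$. Since planarity is decidable in polynomial time, it is at least $3$ unless $\mathrm{P}=\mathrm{NP}$.
\item Does Theorem~\ref{t:main} hold for graphs with maximum degree $3$?
\end{itemize}

\end{document}
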